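\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newcommand{\Q}{\mathbf{Q}}\newcommand{\Z}{\mathbf{Z}}\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}\newcommand{\A}{\mathbf{A}}\newcommand{\D}{\mathbb{D}}
\newcommand{\Qb}{\overline{\Q}}\newcommand{\OO}{\mathcal{O}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Or}{\mathrm{O}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Rel}{\mathrm{Rel}}\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Nm}{\operatorname{Nm}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inv}{\operatorname{inv}}\newcommand{\TT}{\mathsf{T}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fq}{\mathfrak{q}}
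\newcommand{\fc}{\mathfrak{c}}\newcommand{\fm}{\mathfrak{m}}

\begin{document}
\title[Derived Hecke operators on hyperbolic manifolds]{Derived Hecke operators on arithmetic hyperbolic manifolds and motivic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study derived Hecke operators on the middle cohomology, with trivial coefficients, of a closed arithmetic hyperbolic manifold of dimension $2r+1$. On sufficiently generic eigenclasses in the span of the totally geodesic cycles, these operators are computed, up to sign, by a higher Chow cycle on a Shimura variety for $\SO(2r,2)$.

We deduce Venkatesh's rationality conjecture for these classes, with algebraic coefficients, in every odd dimension.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The derived Hecke operators of Venkatesh \cite{V} raise degree in the mod $p^j$ cohomology of an arithmetic manifold. His main conjecture says that they are governed by motivic cohomology. The manifold is usually not an algebraic variety, so a proof must first find a motivic class somewhere else and then connect it to the topology of the manifold. We do both for hyperbolic manifolds of every odd dimension.

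\subsection{The manifolds}\label{setup}
Let $F\neq\Q$ be totally real, with real places $v_1,\dots,v_d$; we embed $F$ in $\R$ by $v_1$. Fix $r\ge1$ and put
$$n=r+1,\qquad m=2r+1.$$
Let $(V,Q)$ be a quadratic space over $F$ of dimension $2n$, of signature $(m,1)$ at $v_1$ and positive definite at the other real places. Let $\chi$ be its discriminant character. Put $G=\Or(V)(\A_f)$ and $\D=\{z\in V_\R:Q(z)=-1\}$. For neat open compact $K\subset G$,
$$Y=Y(K)=\SO(V)(F)\backslash \D\times G/K$$
is a closed oriented hyperbolic $m$-manifold. For $t$ totally positive and $\varphi$ a Schwartz function on $V(\A_f)$ there is a totally geodesic divisor
$$Z(t,\varphi)=\sum_{Q(w)=t}\varphi(g^{-1}w)\,\D_w,\qquad \D_w=\D\cap w^\perp .$$
Sums of products of $r$ such divisors will be called \emph{special classes}.

Fix an irreducible representation $\pi$ of $G$ occurring among the special classes in $H^r(Y,\Qb)$. We assume:
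\begin{itemize}
\item[(a)] The Satake parameters of $\pi$ are those of $\Sigma\boxplus1$, with $\Sigma$ cuspidal on $\GL_m$.
\end{itemize}
Then $H^*(Y)_\pi$ lives in degrees $r$ and $r+1$. The representation $\Sigma$ is self-dual and regular algebraic. For each place $\fp$ of $\Qb$, above a prime $p$, it has an orthogonal Galois representation $\rho_\Sigma$ of determinant $\chi$. The representation attached to $\pi$ is $\rho=\rho_\Sigma\oplus1$. We also assume:
\begin{itemize}
\item[(b)] The image of $\rho_\Sigma\otimes\chi$ has connected Zariski closure.
\end{itemize}
By a theorem of Serre this does not depend on $\fp$. We call $\fp$ \emph{admissible} if $\rho_\Sigma$ is residually absolutely irreducible.

For example, if $V$ is quasi-split at all finite places, one may take $\Sigma=\mathrm{Sym}^{2r}f\otimes\chi$, where $f$ is any non-CM Hilbert newform of parallel weight two and trivial character \cite{NT}. The pole of $L(s,\Sigma\boxplus 1)$ at $s=1$ ensures that a representation with these parameters occurs among the special classes (see \cite{GJS,KM}).

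\subsection{The conjecture}
Let $\OO$ be the ring of integers of a large finite extension of $\Q_p$. A \emph{Taylor--Wiles prime of level $j$} is a good prime $q$ of $F$ with $\chi(q)=1$ and $\Nm q\equiv1$ modulo $p^j$, together with a strongly regular element of the dual torus conjugate to $\bar\rho(\mathrm{Frob}_q)$. Let $A$ be a split maximal torus of $\SO(V_q)$. To a homomorphism $\alpha:A(\mathbf F_q)\to\Z/p^j$, Venkatesh attaches two objects \cite[\S8.4]{V}:
\begin{itemize}
\item[-] a derived Hecke operator $\TT(\alpha)$ of degree one on $H^*(Y,\OO/p^j)_\pi$;
\item[-] a class in $H^1(F_q,\Ad\rho/p^j)$ modulo unramified classes, given by class field theory. Local duality pairs it with any $\fc\in H^1(F,\Ad^*\rho(1))$ unramified at $q$; we write $\langle\alpha,\fc\rangle_q$ for the result.
\end{itemize}
Put $\mathsf V=H^1_f(F,\Ad^*\rho(1))^\vee$. The conjecture concerns an action of $\mathsf V$ on $H^*(Y,\OO)_\pi$ with the following property.
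\begin{quote}
$(*)$ There are Taylor--Wiles primes of every level. For each $j$, and each such prime of sufficiently high level, $\TT(\alpha)$ acts modulo $p^j$ as the element $\langle\alpha,-\rangle_q$ of $\mathsf V/p^j$.
\end{quote}
It asserts that the elements of $\mathsf V\otimes\Q$ which are rational on motivic cohomology preserve rational cohomology \cite[Conjecture 8.8]{V}.

Our main result does not assume that this action exists.

\begin{theorem}\label{main}
There are a quadratic extension $E/F$ and a motive $N$, cut out by Hecke correspondences from the middle cohomology of a Shimura variety $X$ for $\SO(2r,2)$, with the following properties.
\begin{itemize}
\item[(i)] Unless $N=0$, it carries a symmetric pairing, and its realization at every admissible $\fp$ is isometric to $\rho$ over $E$. Thus $\mathfrak{so}(N)^*$ is a coadjoint motive for $\pi$ over $E$.
\item[(ii)] Given $a,b\in H^r(Y(K),\Qb)_\pi$, there is a motivic class $\fc$ for $\mathfrak{so}(N)^*(1)$ over $E$, with coefficients in $\Qb$, such that
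\begin{equation}\label{law}
\int_Y a\cup\TT(\alpha)b\equiv\pm\langle\alpha,\fc\rangle_{\fq}\pmod{p^j}.
\end{equation}
This holds for all $p$ and $q$ outside finite sets, all admissible $\fp\mid p$, all $j$, and all $\alpha$, provided that $q$ is a Taylor--Wiles prime of level $j$ split in $E$. Here $\fq$ is a prime of $E$ above $q$, and the sign is independent of $\alpha$.
\end{itemize}
\end{theorem}

The class $\fc$ does not depend on $p$, $q$ or $j$. It is the projection of an element of $H^{4r+1}_{\mathrm{mot}}(X_E\times X_E,\Qb(2r+1))$. The alternative $N=0$ can only occur if the left side of \eqref{law} always vanishes. Otherwise the coadjoint motive descends to $F$ (Lemma \ref{motive}).

\begin{corollary}\label{cor}
Fix $K$. For all admissible $\fp$ above almost all $p$, Venkatesh's conjecture holds for $\pi$ with coefficients in $\Qb$. That is, under any action satisfying $(*)$, the elements of $\mathsf V\otimes\Qb_p$ that take algebraic values on motivic cohomology preserve $H^*(Y(K),\Qb)_\pi$.
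\end{corollary}

\subsection{Explication}
The variety $X$ is built from a quadratic space that agrees with $V$ at the primes split in $E$. In a twisted sense, $X$ and $Y$ have the same combinatorics of special cycles (\S\ref{sec:hecke}). We use the dictionary
\begin{center}
\begin{tabular}{c|c}
on $Y$ & on $X$\\ \hline
step function with geodesic walls & rational function with special divisor\\
polyhedral cycle & higher Chow cycle\\
closed geodesic & CM point\\
length & $\log|\text{value}|$
\end{tabular}
\end{center}
We represent $a$ by a polyhedral cycle that can be carried across to $X$ (\S\ref{sec:exist}). The left side of \eqref{law} is then the holonomy of $\alpha$ around a geodesic polygon. The side lengths of this polygon are logarithms of algebraic numbers, and the holonomy is $\alpha$ of the same numbers. These numbers are also CM values on $X$ (\S\ref{sec:lengths}). So the holonomy equals a cup product in the \'etale cohomology of $X$ (\S\ref{sec:compare}), and on $X$ the derived Hecke operators can be computed (\S\ref{sec:spectral}).

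\subsection{Earlier work}
The conjecture is checked for tori in \cite[\S9]{V}. Its coherent analogue is known for dihedral forms of weight one by \cite{DHRV,Z}, in various degrees of generality. Archimedean evidence is given in \cite{PV,HP}. We know of no published case concerning cusp forms in the singular cohomology of a nonabelian group.

Several of our tools come from elsewhere. For $r=0$, Lemma \ref{twolifts} is Hecke's coincidence between real and imaginary quadratic theta series \cite{He}. Our special functions are the lifts of Borcherds and Bruinier \cite{Bo,Br}, and Lemma \ref{green} follows an idea of Ehlen and Sankaran \cite{ES}. Higher Chow cycles made from modular units go back to Beilinson and Flach \cite{Fl}, and those made from Borcherds products are studied by Ma \cite{Ma}. We also recall that a link between such cycles and the coherent cohomology of Siegel varieties has been proposed in lectures by L.~Xiao. The transgression forms of \S\ref{sec:exist} are those of \cite{KM,Ga}. The growth estimate there adapts Pollack's proof \cite{Po} of the convergence theorem of Bruinier and Raum \cite{BR}.

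\subsection{Further discussion and problems}
The result falls short of the full conjecture in the following ways.
\begin{itemize}
\item[(a)] It says nothing about classes orthogonal to the geodesic cycles, and it has $\Qb$ in place of $\Q$.
\item[(b)] We do not determine the sign in \eqref{law}, and we do not construct the action $(*)$. Venkatesh constructs it under hypotheses on Galois representations, in a setting which does not literally include ours.
\item[(c)] We do not show that $\fc$ extends to an integral model at the bad primes. In Corollary \ref{cor}, motivic cohomology means the motivic classes whose realization lies in $H^1_f$.
\item[(d)] We use Arthur's classification, and so inherit its reliance on the twisted weighted fundamental lemma.
\end{itemize}

\subsection{Notation and quoted results}\label{notation}
We regard $\Qb$ as a subfield of $\C$, and write $R$ for its valuation ring at $\fp$. Haar measures take rational values, and $\int_Y$ means $\mathrm{vol}(K)\int_{Y(K)}$. For a quadratic space $U$ of dimension $2n$ and character $\chi_U$, let $S(U^k)$ be the Weil representation of $\Sp_{2k}(\A_f)\times\Or(U)(\A_f)$ on $\Qb$-valued Schwartz functions. The Gram matrix of a tuple $x$ is $Q(x)$. We write $T\gg0$ for ``totally positive definite,'' and $e(T\tau)$ for the usual exponential in a Fourier expansion. We use the following facts.
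\begin{itemize}
\item[(T1)] Howe duality and the conservation relation hold at all places \cite{Ho,GT,SZ}. The first nonzero global theta lift of a cuspidal representation is cuspidal and irreducible.
\item[(T2)] Let $L\subset U_\lambda$ be a self-dual lattice. The spherical Hecke algebras of $\Or(U_\lambda)$ and $\Sp_{2k}$ act compatibly on $1_{L^k}$ \cite{Ra}. Their Satake parameters are related by
$$t_{\Or}=\chi_U(\lambda)t_{\Sp}\oplus[2n-2k-1]\ \ (k<n),\qquad \chi_U(\lambda)t_{\Sp}=t_{\Or}\oplus[2k-2n+1]\ \ (k\geq n),$$
where $[2i+1]=\mathrm{diag}(\Nm\lambda^{i},\dots,\Nm\lambda^{-i})$.
\item[(T3)] The classes of special cycles are the Fourier coefficients of the class of the Kudla--Millson theta form, which is a holomorphic modular form of parallel weight $n$ \cite{KM}.
\item[(A)] Arthur's multiplicity formula holds for generic parameters of $\Or(U)$ \cite{CZ}. For a parameter $\Sigma'\boxplus1$ with $\Sigma'$ cuspidal, it says that of two members of the global packet differing by $\det$ at one place, exactly one is automorphic, with multiplicity one.
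\item[(G)] Let $X$ be a compact Shimura variety for $\SO(2r,2)$, and let $\lambda\nmid p$. Every constituent of the Weil group at $\lambda$, acting on the $\pi'$-isotypic part of $H^*(X,\Qb_p(r))$, occurs in the semisimple parameter of $\pi'_\lambda$. This is the weak compatibility theorem of \cite{DHKZ}. We need it only for constituents of principal series.
\end{itemize}
By (A), $H^r(Y)_\pi$ is irreducible, so it consists of special classes.

\section{Hecke's identity in higher rank}\label{sec:hecke}

\subsection{A second quadratic space}\label{choice}
Choose $E=F(\sqrt{\mathsf d})$, with $\mathsf d$ negative at $v_1$ and positive at $v_2,\dots,v_d$. We require $E$ to split above $2$ and at the finite places where $V$ or $\pi$ ramifies, and to ramify at some finite place. Let $\eta$ be its character. ``Split'' will mean finite and split in $E$.

Write $V=V_0\oplus\langle1\rangle$ and put
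$$V'=V_0\oplus\langle\mathsf d\rangle,\qquad G'=\Or(V')(\A_f).$$
The space $V'$ has signature $(2r,2)$ at $v_1$, is definite at the other real places, and has character $\chi'=\chi\eta\ne1$. At split places we identify $V$ with $V'$, and we use the same Haar measures. Note that $\chi'$ has the same sign at all real places, whereas $\chi$ and $\eta$ each have different signs at $v_1$ and $v_2$.

Let $\mathrm{sp}$ be the spinor norm, equal to $Q(u)$ on the reflection in $u$. Let $\nu=\eta\circ\mathrm{sp}$, an automorphic character of $\Or(V)$.

\begin{lemma}\label{twolifts}
There is an automorphic character $\nu'$ of $\Or(V')$, equal to $\eta\circ\mathrm{sp}$ on $\SO(V')$ and trivial at split places, such that $\nu$ and $\nu'$ have the same theta lift $\Pi$ to $\Sp_{2m}$. This lift is irreducible and cuspidal.
\end{lemma}

\begin{proof}
The stabilizer of $2r$ vectors in $V$ contains the rotation group of a plane. The quadratic field of this plane is complex at $v_2$, so it is not $E$. Hence $\nu$ is nontrivial on the stabilizer, and the lift of $\nu$ to $\Sp_{4r}$ vanishes. On the other hand $\nu$ is trivial on $\Or(V_0^\perp)$. So the lift $\Pi$ to $\Sp_{2m}$ has a nonzero Fourier coefficient at a Gram matrix $T_0$ of $V_0$. By (T1) it is irreducible and cuspidal.

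By (T2), the parameter of $\Pi$ is
$$\chi[m]\oplus\chi'[m]\oplus\eta .$$
Therefore $L^S(s,\Pi\otimes\chi')$ has a pole at $s=r+1$. A theorem of Kudla and Rallis \cite[Theorem 7.2.5]{KR} says that a pole at $s_0>0$ forces a nonzero lift to some quadratic space of dimension $2m+2-2s_0$ and character $\chi'$. Here the dimension is $2n$. The space represents $T_0$ at every place, because each $\Pi_v$ has a nonzero Fourier functional at $T_0$. So the space is $V'$.

By Howe duality the lift of $\Pi$ to $\Or(V')$ is trivial at split places. By strong approximation it is a character $\nu'$, equal to $1$ or $\eta\circ\mathrm{sp}$ on $\SO(V')$. The first case is excluded by (T2). As above, the lift $\Pi'$ of $\nu'$ is irreducible and cuspidal. It is not orthogonal to $\Pi$, so it is isomorphic to $\Pi$. The same reasoning shows that no cuspidal copy of $\Pi$ is orthogonal to $\Pi'$. Hence $\Pi=\Pi'$.
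\end{proof}

\subsection{Matching}\label{matching}
Let $\D'$ be the space of oriented negative planes in $V'_\R$. Both $\D$ and $\D'$ have two components; let $\nu_\infty$ be $+1$ on one and $-1$ on the other. We extend $\nu_\infty$ from $\D$ to all negative vectors by positive scaling.

Fix generators of $\wedge^{2n}V$ and $\wedge^{2n}V'$. For a tuple $s$ of $2r$ vectors with $Q(s)\gg0$, the Hodge dual of $s_1\wedge\dots\wedge s_{2r}$ is a skew endomorphism $J_s$ of the plane $s^\perp$. Its square is a scalar depending only on $Q(s)$. We scale the generators so that $J_{s'}^2=\mathsf dJ_s^2$ when $s\in V^{2r}$ and $s'\in V'^{2r}$ have the same Gram matrix. Put
$$k=F[J_s]\subset\R,\qquad k'=F[J_{s'}]\subset\C,$$
embedded so that $J_s>0$ and $J_{s'}=\sqrt{\mathsf d}J_s$. The field $k$ is complex at $v_2$, and $k'$ is a CM field. The stabilizers of $s,s'$ in the special orthogonal groups are identified with the norm one tori $k^1,k'^1$. The element $J_s$ orients the geodesics $\D_s=\D\cap s^\perp$, and $J_{s'}$ picks out one point $z^+_{s'}$ of $\D'_{s'}=\{z^+_{s'},z^-_{s'}\}$.

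Let $T$ have size $m$, with totally positive upper left block of size $2r$, and with the same signatures as $V_0$. Suppose that $x=(s,w)\in V^m$ and $x'=(s',w')\in V'^m$ have Gram matrix $T$. Let $w^\perp$ be the projection of $w$ to $s^\perp$, and put
$$O_T(\varphi)=\nu_\infty(w^\perp)\int_G\nu(g)\varphi(g^{-1}x)\,dg,\qquad O'_T(\varphi')=\nu_\infty(z^+_{s'})\int_{G'}\nu'(g)\varphi'(g^{-1}x')\,dg.$$
These depend only on $T$. Each is taken to be zero if its space does not represent $T$.

\begin{prop}\label{match}
There is an $\Sp_{2m}(\A_f)$-submodule $\cS\subset S(V^m)\oplus S(V'^m)$ such that:
\begin{itemize}
\item[(i)] $\cS$ projects onto $S(V^m)$;
\item[(ii)] $O_T(\varphi)=O'_T(\varphi')$ for all $(\varphi,\varphi')\in\cS$ and all $T$ as above;
\item[(iii)] $\cS$ is the tensor product of a space of pairs at the nonsplit places with the common Schwartz space at the split places.
\end{itemize}
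\end{prop}

\begin{proof}
The two theta lifts map both complex Schwartz spaces onto $\Pi_f$. By Howe duality we can take the maps to agree at split places. The $T$-th Fourier coefficient of the first lift is the product of $\int_G\nu(g)\varphi(g^{-1}x)dg$ with an archimedean integral $W_x$. The same holds for the second lift, with $W'_{x'}$.

Since the coefficient at $T_0$ is nonzero, $W_x$ and $W'_{x'}$ factor through $\Pi_\infty$ and are proportional when $x=x'$ is a basis of $V_0$. Rescale so that they are equal. Now move this basis by the real points of $\GL_m$ and of $H=\SO(V)\times\SO(V')$. We find $W_x=\epsilon(x,x')W'_{x'}\neq 0$, where the sign $\epsilon$ is locally constant and transforms under $H$ by $\nu\nu'$. The sign $\nu_\infty(w^\perp)\nu_\infty(z_{s'}^+)$ has the same two properties. The real Gram matrices in question form a connected set, and $H$ is transitive on the pairs with a given Gram matrix. So the two signs agree up to a constant, which we absorb. Thus functions with the same image in $\Pi_f$ satisfy (ii).

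Take for the factor in (iii) the pairs all of whose symplectic translates satisfy (ii), for every function at the split places. These linear conditions are defined over $\Qb$, so surjectivity descends from $\C$.
\end{proof}

The finite part of $\eta$ takes the value $-1$ at $-1$. From the action of $\GL_m(F)$ on $\cS$ we therefore get the following rule.
\begin{equation}\label{swap}
\text{\emph{Transposing two variables and negating one component preserves $\cS$.}}
\end{equation}

\section{Special functions and special chains}\label{sec:chains}

\subsection{}\label{negl}
Put $X=X(K')=\SO(V')(F)\backslash\D'\times G'/K'$. This is a finite union of Shimura varieties, smooth and projective over $F$, of dimension $2r$. Let $\omega$ be the tautological line bundle, with its invariant metric. The divisors $Z(t,\varphi)$ are defined as on $Y$. A local equation for $\D'_w$ is the section $(w,\cdot)$ of $\omega^{-1}$. The resulting identification of the normal bundle with $\omega^{-1}$ is defined over $F$, by the theory of canonical models \cite{Mi}.

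We write $\nu$ for the locally constant function $\nu_\infty(z)\nu(g)$ on $Y$, and also for $\nu_\infty(z)\nu'(g)$ on $X$. Galois acts on the latter through $\eta$. In the rest of this section $U$ is $V$ or $V'$.

Every locally constant function is a sum of characters, and each character has the form $\mu\circ\mathrm{sp}$ on $\SO(U)$. We call the function \emph{negligible} if only $\mu=1$ and $\mu=\chi_U$ occur. For a good place $\lambda$ with $\chi_U(\lambda)=1$, let $\Delta_\lambda$ be the Hecke operator with Satake transform $\det(1-t_{\Or})$. By (T2),
\begin{equation}\label{Delta}
\Delta_\lambda1_{L^k}=0\quad\text{for }k\le r.
\end{equation}
If $\mu(\lambda)=-1$, then $\Delta_\lambda$ acts on $\mu\circ\mathrm{sp}$ by a nonzero rational number $\mu(\Delta_\lambda)$. So every equivariant map from $S(U)$ to locally constant functions has negligible values.

\subsection{Relations}
Let $\mathcal M$ be the space of holomorphic Hilbert modular forms of parallel weight $n$ and all levels, with algebraic Fourier coefficients. Let $M$ be a smooth $\SL_2(\A_f)$-module. A \emph{relation} in $M$ is a finite formal sum $c=\sum_t[t]\varphi_t$, with $\varphi_t\in M$ and with $t\gg0$ or $t=0$, such that
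$$\sum_t\big(t\text{-th Fourier coefficient of }h(\varphi_t)\big)=0$$
for every equivariant $h:M\to\mathcal M$. The relations form a space $\Rel(M)$, functorial in $M$. For $M=S(U)$ we abbreviate $\varphi_{Q(w)}(g^{-1}w)$ to $c(w)$.

A \emph{special function} with relation $c\in\Rel(S(U))$ is:
\begin{itemize}
\item[-] on $Y$, a function $\Phi$ which is locally of the form $\text{const}+\frac12\sum_wc(w)\sgn(w,z)$, the sum being over nearby walls, with $\sgn0=0$;
\item[-] on $X$, a formal product $\Psi$, with exponents in $\Qb$, of rational sections of powers of $\omega$ defined over $F$, having weight $c(0)$ and divisor $\sum_{w\ne0}c(w)\D'_w$.
\end{itemize}
We further require that the mean of $\Phi$, or of $\log\|\Psi\|$, over connected components be negligible.

Fix a split place $\ell$. Levels at $\ell$ will be pro-$\ell$ groups.

\begin{lemma}\label{exist}
Fix a finite dimensional space $S_0$ of Schwartz functions away from $\ell$. For almost all $p$, every $R$-valued relation in $S_0\otimes S(U_\ell)$ belongs to a special function with coefficients in $R$, whose level away from $\ell$ is fixed. If $U=V'$ and $r=1$, we assert this only for bounded level at $\ell$.
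\end{lemma}

\begin{proof}
By (T3) the divisor of the relation, less $c(0)\omega$ on $X$, is zero in complex cohomology. On $Y$ this gives a function with the right jumps, since $H^1(Y,R)$ is torsion free. On $X$ the group $H_1(X(\C),\Z)$ is finite, and we get a section with the right divisor once its order is prime to $p$. For bounded level this excludes finitely many $p$. For $r\ge2$ the same holds uniformly in the level at $\ell$, because $\mathrm{Spin}(V')$ has real rank two and finite congruence kernel (Kneser, Raghunathan, Tomanov; see \cite{PR}).

Only finitely many quadratic characters $\mu$ can occur in the mean, whatever the level at $\ell$. For each $\mu\ne1,\chi_U$, fix a good $\lambda$ with $\chi_U(\lambda)=1$ and $\mu(\lambda)=-1$. Apply $1-\Delta_\lambda/\mu(\Delta_\lambda)$. This removes $\mu$ from the mean, and by \eqref{Delta} it does not change the relation.
\end{proof}

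\subsection{Green functions}
For a Hilbert modular variable $\tau$ put $v=\mathrm{Im}\,\tau_1$. Define
$$\zeta_v(w,z)=\tfrac12\sgn(w,z)\,\mathrm{erfc}\big(\sqrt{\pi v}\,|(w,z)|\big)\ \text{ on }\D,\qquad \zeta_v(w,z)=E_1\big(4\pi v|Q(w_z)|\big)\ \text{ on }\D'.$$
Here $w_z$ is the projection of $w$ to the plane $z$, and $E_1(x)=\int_1^\infty e^{-xy}dy/y$. Put
$$\Xi(\tau,\varphi)=\sum_{w\ne0}\varphi(g^{-1}w)\zeta_v(w,z)e(Q(w)\tau).$$
A function $f(\tau,\varphi)$, linear in $\varphi$, is called \emph{modular} if $f(\cdot,\gamma\varphi)|_n\gamma=f(\cdot,\varphi)$ for all rational $\gamma$. It need not be holomorphic.

\begin{lemma}\label{green}
We have $\Xi=\Upsilon+\sum_t\Gamma_t\,e(t\tau)$, where $\Upsilon$ is modular and is smooth on $Y$ or $X$. Modulo negligible functions, $\Gamma_t(\varphi)$ is independent of $\tau$ and vanishes unless $t\gg0$. For a special function with relation $\sum[t]\varphi_t$, the sum $\sum\Gamma_t(\varphi_t)$ equals $\Phi$, respectively $-\log\|\Psi\|^2$, modulo negligible functions.
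\end{lemma}

\begin{proof}
Let $\mathsf D$ be $-d$ on $Y$ and $dd^c$ on $X$. Let $\theta$ be the Kudla--Millson form, and $\theta^h$ its harmonic projection. For $t\ne0$ we have $\mathsf D\Xi_t+\delta_{Z(t,\varphi)}=\theta_t$. On $X$ this is \cite{Ku}, and on $Y$ it is the derivative of the error function. Let $\Upsilon$ be the solution of $\mathsf D\Upsilon=\theta-\theta^h$ with mean zero. It is modular because $\theta$ is. Then $\mathsf D\Gamma_t+\delta_{Z(t,\varphi)}$ is the harmonic form of $Z(t,\varphi)$. This determines $\Gamma_t$ up to its mean, and the mean is negligible by \S\ref{negl}.
\end{proof}

We shall need to move divisors without introducing denominators.

\begin{lemma}\label{move}
Fix an open compact subgroup $C\subset\SL_2(\A_f^\ell)$. The following holds for almost all $p$. Let $t\gg0$, let $f\in S(U_\ell)$ be $R$-valued, and let $S\subsetneq U_\ell$ be a nondegenerate subspace. Then there are $t_i$, and $R$-valued $f_i$ vanishing on $S$, such that
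$$[t]\varphi\otimes f-\sum_i[t_i]\varphi\otimes f_i$$
is a relation for every $C$-fixed vector $\varphi$ of every smooth $\SL_2(\A_f^\ell)$-module.
\end{lemma}

\begin{proof}
Let $\mathsf w\in\SL_2(F_\ell)$ be the Weyl element. Choose an $R$-valued $f_0\in S(S^\perp)$ with $f_0(0)=0$ and $(\mathsf wf_0)(0)=1$. Put $f''=\mathsf w^{-1}(f|_S)\otimes f_0$. Then $f''$ and $f-\mathsf wf''$ both vanish on $S$.

Suppose that $p$ is prime to $\ell$, to the level of $C$ and to the discriminant of $F$. By the $q$-expansion principle \cite{Rap}, $\mathsf w$ preserves the $p$-integrality of Fourier expansions of $C$-fixed forms. So, on forms of the level of $\varphi\otimes f''$, the $t$-th coefficient of the $\mathsf w$-translate is a finite $R$-linear combination of Fourier coefficients. This gives the relation.
\end{proof}

The $f_i$ have compact support, so they also vanish on all subspaces close to $S$.

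\subsection{Special chains}
Let $T\gg0$ have size $k$, let $\varphi\in S(U^k)$, and take a special function with relation $c$. For a tuple $s$ we write $S$ for its span, and $\delta_s=\delta_{s_1}\wedge\dots\wedge\delta_{s_k}$ for the current of $\D_s$. Form
$$\sum_{Q(s)=T}\varphi(g^{-1}s)\,\Phi\,\delta_s\ \text{ on }Y,\qquad \sum_{Q(s)=T}\varphi(g^{-1}s)\,(\D'_s,\Psi^S)\ \text{ on }X.$$
Here $\Psi^S$ is the restriction to $\D'_s$ of $\Psi/\prod_{0\ne w\in S}(w,\cdot)^{c(w)}$. It has weight $\sum_{w\in S}c(w)$.

A \emph{special chain} is a finite sum of such expressions. Its \emph{symbol} is
$$\sum[T]\,\varphi\otimes c\in\bigoplus_T\Rel(S(U^{k+1})),$$
where $\SL_2$ acts in the last variable. The chain is \emph{closed} if its boundary is zero and, on $X$, if the total weight on each subvariety is also zero. A closed chain has a class in $H^k(Y)$, respectively in $\mathrm{CH}^{k+1}(X,1)=H^{2k+1}_{\mathrm{mot}}(X,\Z(k+1))$, with the appropriate coefficients.

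Let $\xi$ be a closed special chain with $k<2r$, and let $Z=Z(t,\varphi_1)$. The subspaces $g_\ell^{-1}S$ occurring in $\xi$ form a compact set. Split this set into finitely many open pieces, so that on each piece Lemma \ref{move} gives a relation
$$c_S=[t]\varphi_1-Z_S,$$
where the Schwartz functions of $Z_S$ vanish on the subspaces of that piece. Choose a special function $\Phi_S$ or $\sigma_S$ for each $c_S$.

\begin{lemma}\label{product}
The product of $\xi$ with $Z$ is the class of a closed special chain. Each term $\varphi\otimes c$ of the symbol of $\xi$ contributes to its symbol the two terms
$$(s,y,w)\mapsto\varphi(s)Z_S(y)c(w)\qquad\text{and}\qquad(s,w,y)\mapsto\mp\varphi(s)c(w)c_S(y).$$
The sign is $-$ on $Y$ and $+$ on $X$. The first $k+1$ vectors run over all totally positive Gram matrices extending $T$. If all the data have coefficients in $R$, and $p$ is odd, the identity holds over $R$.
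\end{lemma}

\begin{proof}
On $Y$, displace each wall $(y,z)=0$ of $Z$, $Z_S$ and $\Phi_S$ to $(y,z)=\varepsilon$. For small $\varepsilon\neq0$, its intersections with $\D_s$ and $\D_{s,w}$ are transverse or empty. We have $Z=Z_S+d\Phi_S$. Since $d(\Phi\Phi_S\delta_s)$ is a boundary, $\xi\wedge Z$ is homologous to
$$\sum\varphi(g^{-1}s)\big(\Phi\,\delta_s\wedge Z_S-\Phi_S\,\delta_s\wedge d\Phi\big).$$
Average over $\pm\varepsilon$ and let $\varepsilon\to0$. This is a homotopy to the stated chain; the averaging accounts for the convention $\sgn0=0$.

On $X$, let $W=S+Fw$ index a divisor on a component of $\xi$. Let $f_W$ be an equation of $Z$ near its generic point, chosen independently of $S$. In the Gersten complex, the product is the sum over $S\subset W$ of the tame symbols $\partial_W\{f_W/\sigma_S,\Psi^S\}$, with multiplicities $\varphi(g^{-1}s)$. The two entries have orders
$$i=\sum_{y\in W-S}Z_S(y),\qquad i'=\sum_{w\in W-S}c(w).$$
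So the tame symbol is
$$(\Psi^W)^{i}\,(\sigma_S^W)^{i'}\,(f_W^W)^{-i'}\prod_{y,w}(-w/y)^{Z_S(y)c(w)},$$
where $w/y\in F^\times$ is the ratio in $W/S$. The factors $f_W^W$ cancel in the sum, because $\xi$ is closed. The constants $-w/y$ are special functions with zero relation, so they do not affect the symbol.
\end{proof}

\section{Representing a class by a special chain}\label{sec:exist}

\subsection{}
Let $M$ be a smooth $\Sp_{2n}(\A_f)$-module with a surjection onto $S(V^n)$. Let $P$ be the Siegel parabolic, and let $\SL_2$ act in the last variable. Put
$$C_1(M)=\bigoplus_{T'\gg0}\Rel(M),$$
with $T'$ of size $r$. Let $C_0(M)$ be the largest quotient of $\bigoplus_{T\gg0}[T]M$, with $T$ of size $n$, in which the formal series $\sum_T[T]\varphi\,e(T\tau)$ is modular under $P(F)$. Define $\partial:C_1\to C_0$ by
$$[T'][t]\varphi\longmapsto\sum_{T=\left(\begin{smallmatrix}T'&*\\ *&t\end{smallmatrix}\right)\gg0}[T]\varphi .$$
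The special cycles of codimension $n$ satisfy the equations defining $C_0$, as cycles, on both $Y$ and $X$. So a special chain whose symbol comes from $\ker\partial$ has no boundary. The advantage of $\ker\partial$ is that it makes no reference to $Y$.

\begin{prop}\label{represent}
For every $a\in H^r(Y(K))_\pi$ there is an element of $\ker\partial$ whose chain $\xi$ on $Y$ satisfies
$$\int_Y\nu\xi\cup a'=\int_Ya\cup a'\quad\text{for all }a'\in H^{r+1}(Y(K))_\pi.$$
\end{prop}

The proof takes the rest of the section. If the proposition fails, some $a'\ne0$ is orthogonal to all the $\nu\xi$. Let $\psi$ be the harmonic form of $\nu a'$; it belongs to $\pi\otimes\nu$. We shall attach to $\psi$ a nonzero cuspidal harmonic $(0,1)$-form for $\Sp_{2n}$, and then show that it is $\bar\partial$-exact.

We record a consequence of assumption (b) and Chebotarev's theorem.
\begin{equation}\label{cheb}
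\parbox{0.85\textwidth}{\emph{There are infinitely many $\lambda$, with prescribed values of $\chi(\lambda)$ and $\eta(\lambda)$, such that $(\rho_\Sigma\otimes\chi)(\mathrm{Frob}_\lambda)$ has no eigenvalue $-1$.}}
\end{equation}
If $\chi(\lambda)=1$ and $\eta(\lambda)=-1$, then $\Delta_\lambda$ is nonzero on $\pi\otimes\nu$. By \eqref{Delta}, the lift of $\pi\otimes\nu$ to $\Sp_{2r}$ vanishes, and $\psi$ is orthogonal to every negligible multiple of a special cycle of codimension $r$. So negligible functions may be ignored below.

\subsection{A form of type $(0,1)$}
For a positive definite matrix $v$ of size $k$, consider the following forms on $\R^k$:
$$\Omega_v=(\det v)^{1/2}e^{-\pi v[u]}du,\qquad \zeta_v=\int_1^\infty\iota_{u/2}\,\Omega_{yv}\,\frac{dy}y .$$
Then $d\zeta_v=\delta_0-\Omega_v$. A tuple $x$ gives a map $\D\to\R^k$, $z\mapsto((x_i,z))_i$. The pullback $x^*\Omega_v$ is the Kudla--Millson form, and for $k=1$ the pullback $x^*\zeta_v$ is our earlier function. A variation $\dot v$ acts on these forms as the Lie derivative along $\mathsf x=\frac12v^{-1}\dot vu$. Hence
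\begin{equation}\label{vary}
\dot\zeta_v=-\iota_{\mathsf x}\Omega_v+d\,\iota_{\mathsf x}\zeta_v .
\end{equation}

Now let $\tau$ be a Hilbert--Siegel variable of genus $n$. Take $v=\mathrm{Im}\,\tau_1$ and $\dot v=\bar\partial v$. For $\varphi\in M$, using its image in $S(V^n)$, put
\begin{align*}
\mathcal G(\tau,\varphi)&=\int_Y\sum_{x\in V^n}\varphi(g^{-1}x)\,x^*(\iota_{\mathsf x}\Omega_v)\wedge\psi\;e(Q(x)\tau),\\
\mathcal E(\tau,\varphi)&=\int_Y\sum_{\mathrm{rank}\,x=n}\varphi(g^{-1}x)\,x^*\zeta_v\wedge\psi\;e(Q(x)\tau).
\end{align*}
The form $\zeta_v$ has Gaussian decay and an integrable singularity, and $\Nm\det Q(x)$ is bounded away from zero in the second sum. So $\mathcal E$ converges and has moderate growth. It is modular under $P(F)$.

\begin{lemma}\label{harmonic}
$\mathcal G$ is a nonzero modular $(0,1)$-form of weight $n$. It is cuspidal and harmonic, and $\bar\partial\mathcal E=-\mathcal G$.
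\end{lemma}

\begin{proof}
At $v_1$, the Schwartz function in $\mathcal G$ is the Gaussian times a polynomial. This polynomial is an $r\times r$ minor in the positive coordinates times a negative coordinate, symmetrized in the two column indices. Such polynomials span the joint harmonics of type $\wedge^r\otimes\sgn$ for $\Or(m)\times\Or(1)$ and of type $(n,\dots,n,n-2)$ for $\mathrm U(n)$. The latter is the type of $(0,1)$-forms of weight $n$. So $\mathcal G$ is modular, and it lies in the theta lift of $\pi\otimes\nu$ to $\Sp_{2n}$.

This lift is cuspidal, since the previous one vanishes. By \cite[Theorem 1.3]{GQT}, it is nonzero provided that $L(1,\pi\otimes\nu)\ne0$ and all the local lifts are nonzero. The $L$-value is $L(1,\Sigma\otimes\eta)L(1,\eta)\ne0$. We check the local lifts.
\begin{itemize}
\item[-] Where $\nu$ is trivial, $\pi$ already lifts to $\Sp_{2r}$.
\item[-] At inert places, $\pi\otimes\nu$ is spherical, and spherical representations lift to $\Sp_{2n}$.
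\item[-] At places ramified in $E$, the parameter of $\pi\otimes\nu\otimes\det$ does not contain the trivial character. So this representation does not lift to $\Sp_{2r}$ \cite{AG}. By the conservation relation, $\pi\otimes\nu$ lifts to $\Sp_{2n}$.
\item[-] At $v_1$, the representation $\pi$ contains $\wedge^r\otimes1$ and lifts to $\Sp_{2r}$. All of its $\Or(m)$-types have a first column of length $r$. After twisting by $\nu\det$ the length is $r+1$, which prevents a lift to $\Sp_{2r}$. We conclude by conservation again.
\end{itemize}
The types of $\pi\otimes\nu$ at $v_1$ are $(i,1,\dots,1)\otimes\sgn^i$ with $i\ge1$. Among them $\wedge^r\otimes\sgn$ has minimal degree. By \cite{Ho} its joint harmonics survive in the lift, so $\mathcal G\ne0$.

The lift has infinitesimal character $(r,\dots,1,0)$ at each real place. Holomorphic forms of weight $n$ have the same infinitesimal character, so $\mathcal G$ is harmonic by Kuga's lemma. Tuples of lower rank contribute nothing to $\mathcal G$, by cuspidality. The last assertion now follows from \eqref{vary}.
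\end{proof}

\subsection{A formal primitive}
By hypothesis, the functional $\int\xi\wedge\psi$ on $C_1(M)$ factors through $\partial$. Extend it to a functional $[T]\varphi\mapsto A_T(\varphi)$ on $C_0(M)$. Fix $T'\gg0$, let $a_t(\varphi)$ be the value of this functional on the image of $[T'][t]\varphi$, and put
\begin{equation}\label{f}
f(\tau,\varphi)=\sum_{t\gg0}a_t(\varphi)e(t\tau)-\int_Y\sum_{Q(s)=T'}\Xi\big(\tau,\varphi(g^{-1}s,\cdot)\big)\,\delta_s\wedge\psi .
\end{equation}

We claim that $f$ is modular for $\SL_2(F)$. Let $I_t(\varphi)$ be the integral in \eqref{f} with $\Gamma_t$ in place of $\Xi$. By Lemma \ref{green}, the functionals $a_t-I_t$ annihilate $\Rel(M)$. Spaces of modular forms of fixed level are finite dimensional, so $\sum(a_t-I_t)e(t\tau)$ is holomorphic and modular. The remaining term involves only $\Upsilon$, and the claim follows.

\begin{lemma}\label{growth}
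For each $\varphi$, the coefficient $A_T(\varphi)$ grows at most polynomially in $\Nm\det T$.
\end{lemma}

\begin{proof}
The $\Sp_{2n}(F)$-orbit of $\varphi$ is a finite union of $P(F)$-orbits. Let $B(D)$ be the maximum of $|A_T|$ on a set of representatives, over $\Nm\det T\le D$. It is finite by reduction theory. We shall prove that
\begin{equation}\label{rec}
B(D)\ll D^C\big(1+B(D^{1-1/2n})\big)
\end{equation}
for large $D$; iterating gives the lemma. Here and below $C$ denotes various constants. By reduction theory we may suppose that $\varphi$ lies in a fixed finite part of the orbit, that $T$ lies in a fixed lattice and has entries $O(D)$, and that its upper left block satisfies $\Nm\det T'\ll D^{1-1/n}$.

Let $H\subset P(F)$ be the Heisenberg group with centre $\mathrm{Sym}_r(F)$ and quotient $F^r\otimes F^2$. It is normalized by $\SL_2(F)$. For an integer $l$, let $H_l$ be the preimage of $l^{-1}\OO_F^{2r}$. Define
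$$\mathsf M=\sup_\tau\ \max_{h\in H_l}|f(\tau,h\varphi)|\,\Nm(\mathrm{Im}\,\tau)^{n/2}.$$
The function of $\tau$ here is invariant under a congruence subgroup independent of $l$ and $T'$. Choose $l\ll D$ so that the matrices contributing to the relevant $a_t$ are distinct modulo $l$. Then $A_T(\varphi)$ is an average of the $a_t(h\varphi)$, weighted by roots of unity.

Counting lattice points bounds the integral in \eqref{f}, for $h\varphi$, by $(D/y)^C$ at height $y\le1$. On a Siegel set it is $\ll D^Ce^{-yD^{-C}}$. In particular $\mathsf M$ is finite. Taking Fourier coefficients at height $1/(1+\tr t)$ gives
\begin{equation}\label{hecke}
a_t(h\varphi)\ll(\mathsf M+1)\,D^C(1+\tr t)^C .
\end{equation}
The same bounds hold at the finitely many other cusps.

We now estimate $\mathsf M$ on the Siegel sets at these cusps. The indices $t$ have denominators $O(l^2)$. By \eqref{hecke}, the terms with $\tr t>C'\log D$ contribute at most $(\mathsf M+1)/2$, if $C'$ is large. Hence $\mathsf M\ll D^C(1+\max|a_t|)$, the maximum being over $\tr t\le C'\log D$, all cusps and all $h$.

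Each such $a_t$ is a sum of $O(D^C)$ coefficients $A_{T''}$ of a vector from a fixed finite set, multiplied by roots of unity. The matrix $T''$ has upper left block $T'$ and Schur complement at most $t$. So $\Nm\det T''\ll D^{1-1/n}(\log D)^d$. Together with \eqref{hecke}, this gives \eqref{rec}.
\end{proof}

\subsection{Proof of Proposition \ref{represent}}
By Lemma \ref{growth}, the function
$$\mathcal F=\sum_TA_T\,e(T\tau)-(-1)^r\mathcal E$$
converges and has moderate growth. It is modular under $P(F)$, and $\bar\partial\mathcal F=\pm\mathcal G$.

Take $\tau$ block diagonal, with blocks $\tau',\tau''$ of sizes $r,1$. Modulo exact rapidly decreasing currents,
\begin{equation}\label{star}
\zeta_v\equiv\zeta_{v'}\wedge\Omega_{v''}+(-1)^r\delta_0\,\zeta_{v''}.
\end{equation}
Indeed both sides have the same differential, and the rapidly decreasing cohomology of $\R^n$ vanishes in degree $n-1$. To pull \eqref{star} back by $x$, stop the integrals defining $\zeta$ at a finite bound $y$ and replace $\delta_0$ by $\Omega_{yv'}$. Everything is then smooth, and we let $y\to\infty$ after pairing with $\psi$.

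On the right of \eqref{star} we may include the tuples $(s,w)$ with $s$ of rank $r$ and $w\in S$. For these the second term is zero. The first is pulled back from an odd density on $\R^r$, which is exact.

Consider now the coefficient of $e(T'\tau')$ in $\mathcal F$. Summed over $w$, the first term of \eqref{star} gives the Kudla--Millson series in $\tau''$. The remaining terms give \eqref{f} if $T'\gg0$, and zero otherwise. So $\mathcal F$ is modular under $\SL_2(F)$ at block diagonal points. The translates of these points by the group $H$ are dense, and $\SL_2(F)$ normalizes $H$. So the same holds at all points. Since $P(F)$ and $\SL_2(F)$ generate $\Sp_{2n}(F)$, the function $\mathcal F$ is modular. Integration by parts gives
$$\langle\mathcal G,\mathcal G\rangle=\pm\langle\mathcal F,\bar\partial^*\mathcal G\rangle=0,$$
contradicting Lemma \ref{harmonic}.\qed

\section{Lengths and CM values}\label{sec:lengths}

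\subsection{}
Fix a split place $q$. Let $G_1\subset G$ and $G_1'\subset G'$ be the subgroups where $\det g_q=1$. Let $T\gg0$ have size $2r$. Take special chains on $Y$ and $X$ in which only this $T$ occurs. With the notation of \S\ref{matching}, define
\begin{align*}
L_Y&=\sum\int_{k^1(F)\backslash\D_s\times G_1}\nu\cdot\varphi(g^{-1}s)\,\Phi(z,g)\,dz\,dg,\\
L_X&=\sum\int_{k'^1(F)\backslash\D'_{s'}\times G'_1}\nu\cdot o(z)\,\varphi'(g^{-1}s')\log\|\Psi^{S'}(z,g)\|^2\,dg.
\end{align*}
The sums run over the terms of the chains, $dz$ is arc length, and $o(z^\pm_{s'})=\pm1$. If a space does not represent $T$, its integral is zero.

\begin{prop}\label{lengths}
If the two symbols are the components of an element of $\Rel(\cS)$, then $L_X=2L_Y$.
\end{prop}

\begin{proof}
Negligible functions contribute nothing to these integrals. Indeed, by the signs recorded in \S\ref{choice}, neither $\eta$ nor $\chi'$ is trivial or is the character of $k$. Likewise neither $\eta$ nor $\chi$ is trivial or is the character of $k'$. So $\nu$ times a negligible character is nontrivial on the adelic torus.

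For $(\varphi,\varphi')\in\cS$, let $L_Y(\Xi)$ be the first integral with $\Xi(\tau,\varphi(g^{-1}s,\cdot))$ in place of $\varphi(g^{-1}s)\Phi$. Define $L_X(\Xi)$ similarly, after removing the logarithmic singularities of the terms with $w\in S'$. Those terms then become constant on orbits of the torus, so they contribute zero. On $Y$ the terms with $w\in S$ vanish, and those with $w^\perp$ positive at $v_1$ are odd along each geodesic.

There remain the $w$ with $Q(w^\perp)=-y<0$ at $v_1$. For these we unfold, using
$$\int_{-\infty}^\infty\mathrm{erfc}\big(\sqrt{4\pi vy}\,\cosh z\big)\,dz=E_1(4\pi vy).$$
(Both sides vanish at $v=\infty$ and have the same derivative.) The tuples with a given Gram matrix $\tilde T$ contribute $-E_1(4\pi vy)O_{\tilde T}(\varphi)$ to the relevant Fourier coefficient of $L_Y(\Xi)$. They contribute $2E_1(4\pi vy)O'_{\tilde T}(\varphi')$ to that of $L_X(\Xi)$. By Proposition \ref{match}, $2L_Y(\Xi)+L_X(\Xi)=0$. Therefore
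$$\sum_t\big(2L_Y(\Gamma_t)+L_X(\Gamma_t)\big)e(t\tau)=-2L_Y(\Upsilon)-L_X(\Upsilon).$$
The left side is holomorphic and the right side is modular. So we have an equivariant map $\cS\to\mathcal M\otimes\C$, and every relation annihilates it. Lemma \ref{green} finishes the proof.
\end{proof}

\section{Comparison of derived Hecke operators}\label{sec:compare}

\subsection{}\label{data}
Fix $t_1,\dots,t_r\gg0$ and an element of $C_1(\cS)$, where $\Sp_{2n}$ acts in the first $n$ variables. Expand each of its two components in the last $r$ variables. We obtain finite sums
$$\sum_i\xi_i\otimes Z_i\ \text{ on }Y,\qquad\sum_i\xi'_i\otimes Z'_i\ \text{ on }X.$$
Here the $\xi_i,\xi_i'$ are special chains of codimension $r$, and the $Z_i,Z_i'$ are products of divisors with indices $t_1,\dots,t_r$. Suppose that all the chains are closed.

For almost all split $q$, the levels at $q$ are the full stabilizers of a self-dual lattice $L$. We may then present $Y$ and $X$ using $G_1$ and $G_1'$. The derived Hecke algebra of $(\SO(V_q),\SO(L))$ acts on $H^*(Y,\Z/p^j)$. By the same correspondences it acts on the absolute \'etale cohomology of $X_{E_\fq}$, for $\fq\mid q$. On the latter we have the trace
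$$\inv_\fq\int_X:H^{4r+2}(X_{E_\fq},\Z/p^j(2r+1))\longrightarrow H^2(E_\fq,\Z/p^j(1))=\Z/p^j,$$
normalized by the volume of the level.

\begin{theorem}\label{compare}
For $p$ and $q$ outside finite sets, with $q$ split and prime to $p$, there is a sign such that
$$\sum_i\int_Y\nu\xi_i\cup\TT Z_i=\pm\sum_i\inv_\fq\int_X\nu\xi'_i\cup\TT Z'_i\quad\text{in }R/p^j$$
for every $j$ and every derived Hecke operator $\TT$ at $q$ of degree one.
\end{theorem}

We may assume that $\TT$ translates by some $g_q\in\SO(V_q)$, cups with a homomorphism
$$\alpha:K_q:=\SO(L)\cap\SO(g_qL)\longrightarrow\Z/p^j,$$
and pushes forward. We pass to level $K_q$ and absorb $g_q$ into the Schwartz functions of the divisors. By Proposition \ref{match}(iii) the data still match. We must compare the pairings of $\alpha$ with $\sum\nu\xi_iZ_i$ and with $\sum\nu\xi_i'Z_i'$.

\subsection{Reduction to geodesics and points}
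Apply Lemma \ref{product} $r$ times, with the same choices at $\ell$ on both sides. Away from $\ell$, the Schwartz functions change only by a permutation of the variables.

At each step, the first term of Lemma \ref{product} involves a transposition, and the second carries opposite signs on $Y$ and $X$. The first is the image of the old relation under an equivariant map, and the second is a relation by Lemma \ref{move}. By \eqref{swap}, the new symbols are therefore again the components of relations in $\cS$, after one overall change of sign.

By Lemmas \ref{exist} and \ref{move}, all this takes place over $R$, for $p$ outside a finite set independent of $q$. (When $r=1$ there is only one step. Its choices at $\ell$ do not depend on $q$, so the level is bounded.) We arrive at closed chains of codimension $2r$ with matching symbols: a geodesic polygon on $Y$, and a collection of CM points with values on $X$.

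Break up both chains according to the Gram matrix $T$ of $s$ and the $K_q$-orbit $O$ of $g_q^{-1}s$, where $g_q$ now denotes the component at $q$ of the point $(z,g)$. Proposition \ref{lengths} applies to each piece.

For $s\in O$, the map $\alpha$ restricts to a character of an open compact subgroup of the stabilizer of $s$. The prime $\fq$ identifies $k^1(F_q)$ with $k'^1(F_q)$. Up to an inversion depending only on $\fq$, this is also the identification coming from $V_q=V'_q$. Extend the character to
$$\tilde\alpha:k'^1(F)\backslash k'^1(\A_f)\longrightarrow\Q_p/\Z_p,$$
trivial on the maximal compact subgroup away from $q$. This is possible because, for large $p$, no quadratic extension of $F$ contains $\mu_p$. We make $\tilde\alpha$ depend only on $k'$, the subgroup and its character, and change sign when the character does. We also write $\tilde\alpha$ for the character of $k^1(F)\subset k^1(F_q)$ given by its component at $q$.

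\subsection{The side of $Y$}
Call a point of $\D_s$ \emph{rational} if it lies on a line $Fu$. The jumps of our chain occur at rational points. Given two such points $z_1,z_2$, let $z_2/z_1\in k^1(F)\otimes\Z[\frac12]$ be half the product of the reflections in $u_2$ and $u_1$. If the points lie on the same geodesic, the logarithm of $z_2/z_1$ is their signed distance.

Cut the $(T,O)$-piece of the twisted chain into segments with rational ends. Let $\beta_Y\in k^1(F)\otimes R$ be the sum of the elements $z_2/z_1$, with multiplicities. Then
$$\mathrm{vol}(K)\log|\beta_Y|=L_Y.$$
We claim that the pairing of $\alpha$ with the whole chain is $\pm\sum_{T,O}\tilde\alpha(\beta_Y)$.

The $g_q$ with $g_q^{-1}s\in O$ form a double coset $k^1(F_q)g_0K_q$. After adjusting one overall sign, the formula $\mathsf a(xg_0\kappa)=\tilde\alpha(x)+\alpha(\kappa)$ defines a function on it. Fix a rational point $z_0$ and put
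$$\mathsf a_s(z,g)=\mathsf a(g_q)-\tilde\alpha(z/z_0).$$
This is invariant under $k^1(F)$. So it trivializes the torsor of $\alpha$ over the rational points of the closed geodesics. With these trivializations, the holonomy along a segment is $-\tilde\alpha(z_2/z_1)$.

This gives the claimed formula, apart from a correction at each vertex $(z,g)$ for the changes of trivialization. Let $z$ lie on $Fu$. The correction is
\begin{equation}\label{vertex}
\nu(z,g)\sum_{(s,w)\text{ spanning }u^\perp}\pm\,\varphi(g^{-1}s)c(w)\,\mathsf a_s(z,g),
\end{equation}
with signs depending only on orientations. It is well defined on $Y$, because the chain is closed.

Now $Q(u)$ is negative at $v_1$. By the product formula there is a finite place $\lambda$ with $\eta_\lambda(Q(u))=-1$, and $\lambda\ne q$ because $q$ is split. Multiply $g_\lambda$ on the left by the reflection in $u$. This commutes with the rational stabilizer of $z$, so it permutes the vertices. It fixes the sum in \eqref{vertex} and changes the sign of $\nu$. Hence the corrections cancel, which proves the claim.

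\subsection{The side of $X$}
Let $\mathcal P$ be a Galois orbit of CM points over $k'$, or equivalently an orbit of $k'^1(\A_f)$. Let $f$ be a Galois equivariant invertible function on $\mathcal P$. The number
$$x=\prod_{P\in\mathcal P}f(P)^{\nu(P)}$$
lies in the biquadratic field $Ek'$, and is inverted by the automorphism fixing $k'$. Let $x\mapsto x^*$ be the automorphism fixing $E$. Complex conjugation fixes $k$, so
$$\beta(f):=x/x^*=|x|^2\in k^1(F),\qquad\log\beta(f)=\sum_P\nu(P)\log|f(P)|^2 .$$

By Shimura reciprocity, the restriction of $\alpha$ to each point of $\mathcal P$ comes from the Galois character $y\mapsto\tilde\alpha(y/\bar y)$ of $k'$, up to a universal sign. By the projection formula, $\mathcal P$ contributes $\tilde\alpha\cup x$ to the Brauer group of $Ek'$. By local reciprocity, the invariants of this class at the primes above $\fq$ add up to $\pm\tilde\alpha(\beta(f))$. So $\mathcal P$ contributes $\pm\frac12\tilde\alpha(\beta(f))$ to $\inv_\fq$.

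The total value of our chain at a point has weight zero, but its factors $\Psi^{S'}$ need not. We therefore extend $\beta$ to sections of powers of $\omega$. Choose $y\in k'^1(\A_f)$ with $\nu'(y)=-1$. It acts on $\omega|_{\mathcal P}$ by an isometry defined over $k'$. Put $\beta(f)=\beta(f/y^*f)^{1/2}$ in $k^1(F)\otimes\Z[\frac12]$. Its logarithm is $\sum\nu(P)\log\|f(P)\|^2$. So $\beta$ is multiplicative and extends the earlier definition.

We can now regroup the contributions according to $(T,O)$. Passing from $z^+_{s'}$ to $z_{s'}^-$ changes the sign of $\tilde\alpha$. The result is that the pairing of $\alpha$ with the chain on $X$ is $\pm\frac12\sum_{T,O}\tilde\alpha(\beta_X)$, where $\beta_X\in k^1(F)\otimes R$ satisfies
$$\mathrm{vol}(K')\log|\beta_X|=L_X.$$

\subsection{Conclusion}
By Baker's theorem \cite{Ba}, the logarithm is injective on $k^1(F)\otimes\Qb$. The module $k^1(F)\otimes R$ is torsion free. So Proposition \ref{lengths} gives, in additive notation,
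$$\mathrm{vol}(K'^q)\,\beta_X=2\,\mathrm{vol}(K^q)\,\beta_Y\quad\text{in }k^1(F)\otimes R.$$
The volumes away from $q$ are units at $p$. Apply $\tilde\alpha$ and sum over $(T,O)$. This proves Theorem \ref{compare}.\qed

\section{Derived Hecke operators on the Shimura variety}\label{sec:spectral}

\subsection{}
Let $\pi'$ be an irreducible representation of $G'$ with parameter $(\Sigma\otimes\eta)\boxplus1$, occurring among the special classes in $H^{2r}(X)$. Put
$$N=\mathrm{Hom}_{G'}(\pi',H^{2r}(X)(r)).$$
This homological motive is cut out by Hecke correspondences. Left multiplication by an element of $\Or(V')(F)$ of determinant $-1$ is an involution $\iota$ of $X$ over $F$, commuting with $G'$. The pairing $\int_Xx\cup\iota^ny$ induces a nondegenerate form on $N$, unique up to a scalar.

\begin{lemma}\label{motive}
For admissible $\fp$ we have $N_\fp\simeq(\rho_\Sigma\otimes\eta)\oplus1$, and the form is symmetric. The trivial summand is spanned by an algebraic class. Twisting its complement by $\eta$ gives a motive over $F$ with realization $\rho$.
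\end{lemma}

\begin{proof}
The parameter of $\pi'$ at $v_1$ is discrete, so $\pi'$ occurs only in degree $2r$. Each of the $r+1$ relevant discrete series of $\SO(2r,2)$ has two extensions to $\Or(2r,2)$. By (A), exactly one of the two is automorphic with finite part $\pi'$. So $N$ has dimension $2n$, with Hodge numbers $h^{0,0}=2$ and $h^{i,-i}=1$ for $0<|i|\le r$. These are also the Hodge--Tate multiplicities of $\rho'=(\rho_\Sigma\otimes\eta)\oplus1$.

Let $\mathbf H$ be the Zariski closure of the image of Galois on $N_\fp^{\mathrm{ss}}\oplus\rho'$. By (G) and Chebotarev's theorem, the eigenvalues of any element of $\mathbf H$ on $N_\fp$ are among its eigenvalues on $\rho'$. So the weights of a maximal torus on $N_\fp$ are among its weights on $\rho'$. The Hodge--Tate cocharacter separates the latter, and therefore the multiplicities agree. Thus the two representations agree on $\mathbf H^0$.

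The representation $\rho_\Sigma$ is irreducible on $\mathbf H^0$, and $N$ contains a special class defined over $F$. Hence $N_\fp^{\mathrm{ss}}=(\rho_\Sigma\otimes\eta\mu)\oplus1$ for a character $\mu$ of finite order. By assumption (b), each component of $\mathbf H$ maps onto the closure of the image of $\rho_\Sigma\otimes\chi$. Comparing eigenvalues at a generic element of each component gives $\mu=1$.

The special class is not isotropic, for otherwise the trivial character would occur twice. So $N_\fp$ is a direct sum. Every invariant form on it is symmetric.
\end{proof}

\subsection{}\label{local}
Fix $K'$. Choose a spherical Hecke operator $\mathsf e$ which is $1$ on the eigensystem $(\Sigma\otimes\eta)\boxplus1$ and $0$ on the other eigensystems in $H^*(X(K'))$. Let $\fm=(\fp,\mathsf e-1)$. For almost all $p$, the localization of geometric cohomology at $\fm$ is concentrated in degree $2r$, where it is the free module
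$$H=H^{2r}(X_{\bar F},\OO(r))_\fm.$$
Therefore
$$H^{2r+i}(X_{F_q},\OO/p^j(r))_\fm=H^i(F_q,H/p^j).$$
Again for almost all $p$, the module $\pi'^{K'}\otimes N$ is a direct summand of $H$, on which the Hecke algebra at a fixed finite set of places acts as the full matrix algebra of the first factor. The lattice $N$ is unimodular and, for admissible $\fp$, isometric to $\rho$ over $E$.

Let $q$ be a split Taylor--Wiles prime of level $j$, outside a fixed finite set. Each $\alpha$ gives a class in $H^1(F_q,\mathfrak{so}(N)/p^j)$ modulo unramified classes.

\begin{prop}\label{inertia}
There is a sign such that, for all $\alpha$ and all Galois invariant $e\in\pi'^{K'}\otimes N$, we have $\TT(\alpha)e=\pm\alpha\cdot e$ in $H^1(F_q,H/p^j)$ modulo unramified classes.
\end{prop}

\begin{proof}
Let $\mathsf t$ be the given element of the dual torus. Order the coordinates so that $\mathsf t_n=1$. By strong regularity, $\mathsf t_i\ne1$ for $i<n$. The operator $\TT(\alpha)$ pulls back to Iwahori level, projects to the $\mathsf t$-eigenspace, cups with $\alpha$ and pushes forward \cite[\S8.17]{V}.

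Put $\mathsf A=A(\mathbf F_q)/p^j$. Let $\mathcal H$ be the cohomology of the $\mathsf A$-cover of the Iwahori level variety, localized at $\fm$ and $\mathsf t$. The arguments of \cite[\S\S4.4, 6.5--6.8]{V} use only local representation theory, and so apply to $X$. They show that $\mathcal H$ is concentrated in degree $2r$ and free over $\OO[\mathsf A]$, with $\mathcal H/I\mathcal H=H$. Here $I$ is the augmentation ideal. Cup product with $\alpha$ is the connecting map of the extension $\mathcal H/I^2\mathcal H$, pushed out along $\alpha$.

Let $\gamma$ be an element of inertia mapping to a generator of $\mathbf F_q^\times$, and let $\delta_1,\dots,\delta_n$ be the corresponding basis of $\mathsf A$. Since $H$ is unramified at $q$, we can write
$$\gamma\equiv1+\sum_i(\delta_i-1)\kappa_i\pmod{I^2},\qquad\kappa_i\in\mathrm{End}(H/p^j).$$
The value of the cocycle $\TT(\alpha)e$ at $\gamma$ is $\pm\sum\alpha(\delta_i)\kappa_ie$. The $\kappa_i$ commute with Hecke operators away from $q$, so they act on $\pi'^{K'}\otimes N$ through $N$.

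Let $\mathcal H_1\subset\mathcal H$ be the summand on which a Frobenius lift is residually unipotent. Define $N_1\subset N$ likewise. It is a unimodular plane, and $e\in\pi'^{K'}\otimes N_1$. It suffices to show that, on $N_1/p^j$, we have $\kappa_i=0$ for $i<n$, and that $\kappa_n$ is one of the two elements of $\mathfrak{so}(N_1)$ with eigenvalues $\pm1$.

\emph{A quadratic relation.} The representations contributing to $\mathcal H\otimes\Q$ are constituents of principal series at $q$. Their parameters are $\bigoplus\chi_i^{\pm1}$, where $\chi_i(\mathrm{Frob})$ reduces to $\mathsf t_i$ and $\chi_i(\gamma)^{\pm1}$ is the eigenvalue of $\delta_i$. By (G), only $\chi_n^{\pm1}$ occur in $\mathcal H_1$. The monodromy operator there has square zero, and it vanishes unless $\delta_n=1$. Since $\mathcal H_1$ is torsion free, it follows that
$$(\gamma-\delta_n)(\gamma-\delta_n^{-1})=0\quad\text{on }\mathcal H_1.$$
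Modulo $(p^j,I^3)$ this says $(\gamma-1)^2=(\delta_n-1)^2$. Hence, on $N_1/p^j$,
\begin{equation}\label{clifford}
\kappa_n^2=1,\qquad\kappa_i\kappa_n+\kappa_n\kappa_i=0\quad(i<n).
\end{equation}

\emph{Skew symmetry.} The derived Satake isomorphism \cite[Theorem 3.3]{V} is restriction to the torus. So transposition of correspondences acts on Satake transforms by $-1$ on the cocharacter lattice, and trivially on $H^1(A(\mathbf F_q))$. Let $w_0\in\Or(L)$ invert $A$. Conjugation by $w_0$ acts by $-1$ on both. Therefore the transpose of $\TT(\alpha)$ is $-w_0\TT(\alpha)w_0^{-1}$. Since $\det w_0=(-1)^n$, this operator acts on $X$ as $-\iota^n\TT(\alpha)\iota^n$. So each $\kappa_i$ lies in $\mathfrak{so}(N)$.

The algebra $\mathfrak{so}(N_1)$ is commutative of rank one, and \eqref{clifford} now gives what we need.
\end{proof}

\section{The reciprocity law}

\subsection{Proof of Theorem \ref{main}}
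Let $\sigma$ be the Howe lift of $\pi$ to $\Sp_{2r}(\A_f)$. At most one representation $\pi'$ of $G'$ has Howe lift $\sigma$, and by (T2) its parameter is $(\Sigma\otimes\eta)\boxplus1$. If $\pi'$ occurs among the special classes of $X$, let $N$ be its motive; otherwise put $N=0$. Part (i) is Lemma \ref{motive}.

Write $b$ as a sum of classes $Z(t,\varphi_b)$, where $t=(t_1,\dots,t_r)$, $\varphi_b\in S(V^r)$, and $Z$ denotes the product of divisors. We may suppose that each $\varphi_b$ is in the image of a Hecke operator projecting onto $H^r(Y(K))_\pi$. We perform the next three steps for each term, and add the results.

\emph{Choosing the chains.} Let $M\subset\cS$ consist of the pairs whose first component lies in $S(V^n)\otimes\varphi_b$. Proposition \ref{represent} gives an element of $\ker\partial\subset C_1(M)$. As in \S\ref{data}, it yields $\xi\otimes Z(t,\varphi_b)$ on $Y$, where $\nu\xi$ pairs with $H^{r+1}(Y(K))_\pi$ as $a$ does. It also yields $\sum\xi_i'\otimes Z_i'$ on $X$, where the $\xi_i'$ have no boundary.

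\emph{Removing the weights.} Choose a good $\lambda$ as in \eqref{cheb}, with $\chi(\lambda)=\eta(\lambda)=-1$. Apply the spherical Hecke operator of $\Sp_{2n}(F_\lambda)$ whose value on a parameter $(\beta_i^{\pm1},1)$ is $\prod(1-\beta_i)(1-\beta_i^{-1})$. By (T2), it multiplies the $\pi\otimes\nu$-component of $\xi$ by a nonzero constant, which we divide out. On the side of $V'$ it acts as $\Delta_\lambda$. By \eqref{Delta}, $\Delta_\lambda1_{L^n}$ vanishes on linearly dependent tuples. So the chains $\xi'_i$ now have weight zero, and they are closed.

\emph{Isolating $\pi'$.} By (T3), the map $\varphi\mapsto Z(t,\varphi)_\pi$ is given by Fourier coefficients of the theta lift of $\pi$. This lift is cuspidal by (T2), so the map factors through $\pi\otimes\sigma$. The corresponding statement holds for each representation $\pi''$ in $H^{2r}(X)$ with parameter $(\Sigma\otimes\eta)\boxplus1$, and only finitely many such $\pi''$ occur at our level. Apply, in the last $r$ variables, a Hecke operator of $\Sp_{2r}(\A_f)$ which at this level is $1$ on $\sigma$ and $0$ on the lifts of the $\pi''\neq\pi'$. Then apply $\mathsf e^3$, with $\mathsf e$ as in \S\ref{local}. By (T2) this is also a symplectic Hecke operator, and it is $1$ on $\sigma$.

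These operations preserve $\cS$ and do not change $b$. The geometric classes $e_i$ of the $Z_i'$ now lie in $\pi'^{K'}\otimes N$. Their absolute classes over $E_\fq$ lie in the localization at $\fm$, because the Hochschild--Serre filtration has three steps.

Let $\fc$ be the projection to $\mathfrak{so}(N)^*(1)$ of the motivic class $\sum_i\nu\xi'_i\times Z'_i$. Its realization is
$$\mathfrak{so}(N)\ni x\longmapsto\sum_i\int_X\nu\xi_i'\cup x\,e_i .$$
It is unramified outside $p$ and a fixed finite set, so it pairs trivially with unramified classes at $\fq$. Since $\TT(\alpha)$ preserves the $\pi$-part of cohomology, Theorem \ref{compare} and Proposition \ref{inertia} give
$$\int_Ya\cup\TT(\alpha)b=\pm\sum_i\inv_\fq\int_X\nu\xi_i'\cup\TT(\alpha)e_i=\pm\langle\alpha,\fc\rangle_\fq .$$
If $N=0$, the $e_i$ vanish and all three terms are zero.\qed

\subsection{Proof of Corollary \ref{cor}}
Let $a,b$ run over a basis of $H^r(Y(K),\Qb)_\pi$. Given an action satisfying $(*)$, the functional $\mathsf v\mapsto\int a\cup\mathsf vb$ is evaluation at some $\fc'\in H^1_f(F,\Ad^*\rho(1))$. We shall show that $\fc'|_E=\pm\fc$, after inverting $p$. Then $2\fc'$ is the corestriction of $\pm\fc$, so $\fc'$ is motivic, and the corollary follows by Poincar\'e duality.

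Let $E_\infty$ be the extension of $E$ cut out by $\rho$ and $\mu_{p^\infty}$. By $(*)$ there is a Galois element $g$, fixing $\mu_{p^\infty}$, such that $\chi(g)=1$ and $\bar\rho(g)$ is strongly regular. We may suppose that $g$ fixes $E$, since $E$ ramifies at a place where $\rho$ does not. Let $\mathrm{pr}$ be the projection of $\Ad^*\rho(1)$ to its $g$-coinvariants.

Let $h$ fix $E_\infty$. Approximate $gh$ by Frobenius elements, and compare \eqref{law} with $(*)$. For cocycles representing the two classes we find
$$\mathrm{pr}\,\fc'(gh)=\pm\,\mathrm{pr}\,\fc(gh).$$
For each sign, the $h$ satisfying this equation form a fibre of a homomorphism to a torsion free group. A group is not the union of two cosets of subgroups of infinite index. So one of the two homomorphisms is zero. That is, for a suitable sign, $\fc''=\fc'\mp\fc$ satisfies $\mathrm{pr}\,\fc''(h)=0$ for all $h$.

The values $\fc''(h)$ span a subrepresentation of $\Ad^*\rho(1)$ with no $g$-coinvariants. But the closure of the image of $\rho_\Sigma\otimes\chi$ is a connected irreducible subgroup of $\SO_m$. It is therefore semisimple of adjoint type, and each of its nonzero representations has the weight zero. So the span is zero, and $\fc''$ is inflated from $\mathrm{Gal}(E_\infty/E)$. The Lie algebra of this group has a central factor, coming from the cyclotomic character, which acts on $\Ad^*\rho(1)$ by nonzero scalars. Its cohomology therefore vanishes, and $\fc''=0$.\qed

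\begin{thebibliography}{DHKZ}
\bibitem[AG]{AG} H. Atobe and W. T. Gan, \emph{Local theta correspondence of tempered representations and Langlands parameters}, Invent. Math. 210 (2017).
\bibitem[Ba]{Ba} A. Baker, \emph{Transcendental number theory}, Cambridge, 1975.
\bibitem[Bo]{Bo} R. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).
\bibitem[Br]{Br} J. H. Bruinier, \emph{Regularized theta lifts for orthogonal groups over totally real fields}, J. reine angew. Math. 672 (2012).
\bibitem[BR]{BR} J. H. Bruinier and M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi 3 (2015).
\bibitem[CZ]{CZ} R. Chen and J. Zou, \emph{Arthur's multiplicity formula for even orthogonal and unitary groups}, arXiv:2103.07956.
\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, I and II, arXiv:2408.01348 and arXiv:2603.24921.
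\bibitem[DHRV]{DHRV} H. Darmon, M. Harris, V. Rotger and A. Venkatesh, \emph{The derived Hecke algebra for dihedral weight one forms}, Michigan Math. J. 72 (2022).
\bibitem[ES]{ES} S. Ehlen and S. Sankaran, \emph{On two arithmetic theta lifts}, Compos. Math. 154 (2018).
\bibitem[Fl]{Fl} M. Flach, \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. 109 (1992).
\bibitem[GQT]{GQT} W. T. Gan, Y. Qiu and S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014); arXiv:1207.4709.
\bibitem[GT]{GT} W. T. Gan and S. Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. 29 (2016).
\bibitem[Ga]{Ga} L. Garcia, \emph{Superconnections, theta series, and period domains}, Adv. Math. 329 (2018).
\bibitem[GJS]{GJS} D. Ginzburg, D. Jiang and D. Soudry, \emph{Poles of $L$-functions and theta liftings for orthogonal groups}, J. Inst. Math. Jussieu 8 (2009).
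\bibitem[He]{He} E. Hecke, \emph{Zur Theorie der elliptischen Modulfunktionen}, Math. Ann. 97 (1927).
\bibitem[HP]{HP} A. Horawa and K. Prasanna, \emph{Motivic action for Siegel modular forms}, preprint, 2023.
\bibitem[Ho]{Ho} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).
\bibitem[Ku]{Ku} S. Kudla, \emph{Central derivatives of Eisenstein series and height pairings}, Ann. of Math. 146 (1997).
\bibitem[KM]{KM} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).
\bibitem[KR]{KR} S. Kudla and S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).
\bibitem[Ma]{Ma} S. Ma, \emph{Borcherds products approximating Gersten complex}, arXiv:2601.13643.
\bibitem[Mi]{Mi} J. S. Milne, \emph{Canonical models of (mixed) Shimura varieties and automorphic vector bundles}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
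\bibitem[NT]{NT} J. Newton and J. Thorne, \emph{Symmetric power functoriality for Hilbert modular forms}, arXiv:2212.03595.
\bibitem[Po]{Po} A. Pollack, \emph{Automatic convergence for Siegel modular forms}, arXiv:2408.16392; \emph{Automatic convergence for holomorphic modular forms}, arXiv:2603.00838.
\bibitem[PR]{PR} G. Prasad and A. Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Milnor, Bass and Serre}, in Collected papers of John Milnor V, Amer. Math. Soc., 2010.
\bibitem[PV]{PV} K. Prasanna and A. Venkatesh, \emph{Automorphic cohomology, motivic cohomology, and the adjoint $L$-function}, Ast\'erisque 428 (2021).
\bibitem[Ra]{Ra} S. Rallis, \emph{Langlands' functoriality and the Weil representation}, Amer. J. Math. 104 (1982).
\bibitem[Rap]{Rap} M. Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compos. Math. 36 (1978).
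\bibitem[SZ]{SZ} B. Sun and C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).
\bibitem[V]{V} A. Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi 7 (2019), e7.
\bibitem[Z]{Z} R. Zhang, \emph{The Harris--Venkatesh conjecture for derived Hecke operators I: imaginary dihedral forms}, arXiv:2301.00570.
\end{thebibliography}
\end{document}
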